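\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\renewcommand{\O}{\mathcal O}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\mr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathsf T}
\newcommand{\e}{{\rm e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}

\begin{document}

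\title{Operator product expansion algebra\\ of the Gross--Neveu model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the operator product expansion (OPE) converges and is associative in an asymptotically free quantum field theory, without expanding in the coupling. The theory is the massive $O(N)$ Gross--Neveu model on the Euclidean plane, for $N\ge3$ and small renormalized coupling, with the cutoffs removed. We construct composite fields of every dimension. For each factorization length $\rho$ we find a basis of these fields in which the OPE of any number of factors converges geometrically, provided that the factors are within a fixed fraction of $\rho$ of each other and the spectator fields are at distance at least $\rho$. The coefficients obey factorization identities with absolutely convergent sums. The main step is to show that the local fields at one point are complete. For this we continue the correlation functions in the size of the configuration along a complex spiral. Asymptotic freedom lets the spiral become steep enough for a Phragm\'en--Lindel\"of argument.
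\end{abstract}

\section{Introduction}

Wilson's operator product expansion (OPE) \cite{Wilson} replaces a product of local fields by a sum of single fields,
\begin{equation}\label{ope}
\O_{A_1}(x_1)\cdots\O_{A_n}(x_n)\sim\sum_B\C^B_{A_1\dots A_n}(x_1,\dots,x_n)\,\O_B(x_n),
\end{equation}
inside correlation functions with further ``spectator'' fields. It has been proposed \cite{Hollands,HW} to take the coefficients, subject to an associativity law, as the definition of a quantum field theory, and the one-point functions as the description of a state. For this to work, the series has to determine the left side. An asymptotic series does not, since it cannot see terms such as $\exp(-1/|x|)$.

In perturbation theory the situation is well understood. Hollands and Kopper \cite{HK} proved that \eqref{ope} converges for two factors, at each loop order of $\varphi^4_4$-theory. Holland and Hollands \cite{HH} treated three factors. They also proved a factorization identity, on a domain that depends on the loop order. Later work covered massless fields \cite{HHK}, and associativity for any number of factors on the expected domain \cite{HH2}, still order by order.

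Beyond perturbation theory, convergence is known for conformal theories \cite{Mack,PRER}, where it comes from the spectral decomposition of the dilation operator. Without this symmetry, Bostelmann \cite{Bos} derived an asymptotic OPE from a phase space hypothesis, and Iagolnitzer and Magnen \cite{IM} obtained short distance asymptotics in the Gross--Neveu model. There are recent results on composite fields and their singularities in the super-renormalizable sine-Gordon model \cite{KVW,GP}, and on scaling operators at a fermionic fixed point \cite{GMRS}. We know of no proof of convergence in a just renormalizable, asymptotically free theory.

The \emph{first result} of this paper is such a proof for the massive Gross--Neveu model \cite{GN}, which was constructed in \cite{GK,FMRS}, see also \cite{DR,Duch}. Its basic fields are $N\ge3$ Majorana fermions $\psi^i_\pm$ on $\mr^2$. The free massless theory is perturbed by the two monomials
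\begin{equation}
\mathsf M=i\,\psi_+\!\cdot\psi_-,\qquad \mathsf Q=\mathsf M^2,
\end{equation}
whose renormalized coefficients at unit length are called $\mu$ and $g$. Throughout, $\mu>0$ is a small fixed number, which only sets the unit of length, and $g>0$ is any sufficiently small number.

A monomial $\partial^{\alpha_1}\psi\cdots\partial^{\alpha_k}\psi$ has dimension $k/2+\sum|\alpha_i|$. For each $D\in\{0,\frac12,1,\dots\}$ we construct the space $\F_D$ of local fields of dimension at most $D$. It has as many independent elements as there are monomials of dimension at most $D$. A basis $(\O_B)$ of $\F=\bigcup_D\F_D$ is \emph{adapted} if each $\F_D$ is spanned by a subset of it, and $[B]$ denotes the least $D$ with $\O_B\in\F_D$.

\begin{thm}\label{thm1}
Let $0<\theta<1$. There is a constant $\tilde K$, depending only on $N$ and $\theta$, with the following property. For every $0<\rho\le1$ there are an adapted basis $(\O_B)$ and translation invariant coefficients $\C^B_{A_1\dots A_n}(x_1,\dots,x_n;\rho)$, defined for all $n\ge2$ and all distinct points with
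\[
r:=\max_i|x_i-x_n|<\rho/\tilde K,
\]
such that for all $D$ and all $\epsilon>0$
\begin{equation}\label{main}
\Big|\Big\bra\prod_{i=1}^n\O_{A_i}(x_i)\,Y\Big\ket-\sum_{[B]\le D}\C^B_{A_1\dots A_n}\big\bra\O_B(x_n)\,Y\big\ket\Big|
\le C\,r^{-\sum[A_i]-\epsilon}\Big(\frac{\tilde Kr}{\rho}\Big)^{\theta D}.
\end{equation}
Here $Y$ is any product of local fields at distinct points whose distance from $x_n$ is at least $\rho$. The constant $C$ depends on $\epsilon,\theta,\rho,Y$, the $A_i$, and a lower bound for $\min_{i\ne k}|x_i-x_k|/r$, but not on $D$ or $r$. The sum over $B$ converges absolutely. For fixed $D$, the left side of \eqref{main} is also $O(r^{D+1/2-\sum[A_i]-\epsilon})$ as $r\to0$.
\end{thm}

The last sentence says that the series is Wilson's asymptotic expansion, to all orders. The bound \eqref{main} says that it also converges to the correlation function at finite distances and finite coupling. One basis serves all operator products and all spectators.

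\medskip
\noindent
The \emph{second result} is the factorization identity. We extend the coefficients multilinearly, so that their lower indices may be arbitrary local fields.

\begin{thm}\label{thm2}
Let $2\le m<n$ and $\rho'\le1$. Let $x_1,\dots,x_n$ be distinct points with $\max_i|x_i-x_n|<\rho'/\tilde K$, and let $\rho$ satisfy
\[
\tilde K\max_{i\le m}|x_i-x_m|<\rho\le\min_{k>m}|x_k-x_m|.
\]
Then
\begin{equation}\label{fact}
\C^B_{A_1\dots A_n}(x_1,\dots,x_n;\rho')=\sum_C\C^C_{A_1\dots A_m}(x_1,\dots,x_m;\rho)\,\C^B_{CA_{m+1}\dots A_n}(x_m,\dots,x_n;\rho').
\end{equation}
The sum runs over the basis belonging to $\rho$ and converges absolutely.
\end{thm}

For $n=3$ this is a non-perturbative counterpart of the factorization theorem of \cite{HH}.

\medskip
\noindent
The proofs use the convergent fermionic renormalization group \cite{GK,FMRS,Les,GMR}. We repeat the construction of the model, because we need it for complex metrics and complex scales. Composite fields and the asymptotic OPE then follow from a dichotomy for the linearized flow.

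The new step is the passage from an asymptotic to a convergent expansion. Consider a correlation function in which the points $x_i$ are scaled by $\e^{-s}$. We continue it in $s$ by deforming $\mr^2$ inside $\mathbb C^2$, so that the radius $\e^{-\tau}$ picks up a phase which changes at the rate $\log^2\tau$. The free propagator gets worse on such a steep spiral, but only by factors $\tau^{o(1)}$, while the running coupling is $O(1/\tau)$. We obtain a bounded holomorphic function for $|\Im s|<c\,\Re s\,\log^2\Re s$. This region is close enough to a half-plane that a bounded holomorphic function on it cannot decay faster than every exponential, unless it is zero.

The deformation is a version of exterior complex scaling \cite{Simon}, and the metrics it induces are allowable in the sense of Kontsevich and Segal \cite{KS}. Proving completeness by a Phragm\'en--Lindel\"of argument is classical for non-selfadjoint operators and for differential equations in Banach spaces \cite{Keldysh,AN}.

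Section~\ref{sec:context} explains what the theorems do and do not assert. Section~\ref{sec:frame} sets up the renormalization group. In section~\ref{sec:bounds} we construct the model, its local fields and the asymptotic OPE. Section~\ref{sec:complex} contains the analytic continuation. The two theorems are proved in sections~\ref{sec:pf1} and~\ref{sec:pf2}.

\paragraph*{Notations and conventions:} For $Z\in\mathbb C^2$ we write $Z_\pm=Z_1\pm iZ_2$ and $Z^2=Z_+Z_-$. The free massless covariance $S(Z)$ is diagonal in all indices and equals $1/Z_\pm$ on $\psi_\pm$. Its part at distances below $\lambda$ is
\begin{equation}
H_\lambda(Z)=S(Z)f(Z^2/\lambda^2),\qquad f(\sigma)=\exp\big(1-\sqrt{1+\omega^2\sigma}\,\big).
\end{equation}
We put $C_*=H_1-H_{1/L}$ and $C_{\rm low}=S-H_1$, where $L$ is the ratio of consecutive scales. Both are analytic at $Z=0$ and vanish there. Interactions enter with the weight $\e^{+V}$.

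The letter $c$ denotes positive constants depending only on $N$, while $C$ may also depend on parameters already fixed. The parameters are chosen in the order
\[
a_0,\ a_*;\quad L,\ \omega;\quad h_1;\quad h_0;\quad \tau_0;\quad \mu;\quad g.
\]
Of these, $a_0,\mu,g$ are small and the others are large.

\section{Completeness and consistency conditions}\label{sec:context}

The spaces $\F_D$ are defined by short distance behaviour and involve no choice. A basis does involve one, since fields of lower dimension can be added to each $\O_B$. The choice does not affect the validity of an asymptotic expansion. It does affect convergence, which a bad choice destroys even for free fields.

The part of thm.~\ref{thm1} that does not depend on a basis is \emph{completeness}: an operator product can be approximated by elements of $\F_D$, with an error that decays geometrically in $D$. In particular, if a linear combination of spectator products has zero correlation with every local field at $x$, then it has zero correlation with every product of fields near $x$. In this sense one-point functions determine the state locally, as envisaged in \cite{Hollands,HW}.

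The length $\rho$ plays the role of the factorization scale that separates coefficients from condensates \cite{NSVZ}. The bases for two values of $\rho$ differ by a finite renormalization within each $\F_D$. We obtain them by orthogonalization, and they are not explicit. We make no claim about convergence in the BPHZ or minimal subtraction bases. Our constant $\tilde K$ is large, as in \cite{HH}. So we do not reach the full domain of the factorization axiom of \cite{Hollands}, which is known in perturbation theory \cite{HH2}.

Finally, ``the model'' means the continuum limit taken with the cutoff $H_\lambda$. We neither need nor prove that it agrees with the limits taken with other cutoffs in \cite{GK,FMRS,DR,Duch}. Reflection positivity is not used.

\section{The renormalization group framework}\label{sec:frame}

\subsection{Functionals and their norms}

A \emph{geometry} is a pair $(\ell,h)$ of positive functions on $\mr^2$, the local unit of length and the local size of the field. Let $d$ be the distance with line element $|dx|/\ell$. We require that $\log\ell$ and $\log h$ be $c$-Lipschitz for $d$, and that a $1$-separated set have at most $c(1+r)^2$ points in a ball of radius $r$. We fix a maximal $1$-separated set, called the net. The geometry is \emph{flat} if $\ell$ and $h$ are constant.

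A \emph{leg} $\xi$ consists of a point $x$, a multi-index $\alpha$ and a field index. We write $\psi(\xi)=\partial^\alpha\psi^i_\pm(x)$, and give the leg the weight
\[
w_a(\xi)=a^{1+|\alpha|}\,\e^{|\alpha|^2}\,h(x)\,\ell(x)^{-1/2-|\alpha|},\qquad a_0\le a\le a_*.
\]
A functional is a formal series $F=\sum_n\int\psi(\xi_1)\cdots\psi(\xi_n)\,d\nu_n$ with complex measures $\nu_n$. Two series are identified if they give the same alternating forms on compactly supported test functions of Gevrey class $2$. The norm of $F$ \emph{anchored} at $y$ is
\begin{equation}\label{norm}
\|F\|_{y,a}=\inf_{(\nu_n)}\sum_n\int\e^{aR}\prod_{i=1}^nw_a(\xi_i)\,d|\nu_n|,\qquad R=\max_id(y,x_i).
\end{equation}
It is submultiplicative. An \emph{action} is an $O(N)$-invariant functional of even degree without constant term. Its norm is
\[
\|V\|_a=\inf\Big\{\sup_y\|V_y\|_{y,a}\ :\ V=\sum_{y\in{\rm net}}V_y\Big\}.
\]
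We split $V=V_{\rm e}+V_{\rm o}$ into its even and odd parts under $\psi_+\to-\psi_+$. Thus $\mathsf Q$ is even and $\mathsf M$ is odd. At step $j$ of a flow we also use the \emph{graded norm} $\|V_{\rm e}\|+L^{0.9j}\|V_{\rm o}\|$.

A \emph{cutoff function} is a function $\Theta$ with $|\partial^\alpha\Theta|\le c^{1+|\alpha|}\alpha!^2\ell^{-|\alpha|}$. We write $(F\circ\Theta)(\psi)=F(\Theta\psi)$. We fix a partition of unity by cutoff functions $\vartheta_y$, supported within distance $2$ of the net points $y$.

By the Leibniz rule, multiplying legs by cutoff functions maps $\|\cdot\|_{ca}$ boundedly to $\|\cdot\|_a$. So does changing $\ell$ and $h$ by bounded factors. We call such a loss of a factor $c$ in $a$ a loss of \emph{margin}. Lemma~\ref{lem:scale} below restores $a=a_*$, and fewer than a hundred losses occur between two uses of it. We fix $a_*$ so large that $a\ge1$ remains after that many. We then omit $a$ from the notation. Unless stated otherwise, $a=1$ at the end of each renormalization group step.

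\subsection{Integration, change of scale and locality}

Let $\E^T_C(F_1;\dots;F_k)$ be the cumulant of the functionals $F_i(\psi+\,\cdot\,)$ in the Gaussian Grassmann integral with covariance $C$. We write $C(\xi,\xi')$ for the covariance of $\psi(\xi)$ and $\psi(\xi')$, and set
\[
\|C\|=\sup_{\xi,\xi'}\ \e^{a_*d(x,x')}\frac{|C(\xi,\xi')|}{\hat w(\xi)\hat w(\xi')},\qquad \hat w=\e^{|\alpha|^2/3}\,h\,\ell^{-1/2-|\alpha|}.
\]
The next lemma is the usual fermionic tree bound in these norms. It is proved in appendix~\ref{app:A}.

\begin{lemma}\label{lem:int}
{\rm(a)} Let $w$ be any leg weight and $a>0$. Assume that $C(\xi,\xi')=\bra f_\xi,g_{\xi'}\ket$ for Hilbert space vectors with $\|f_\xi\|,\|g_\xi\|\le w(\xi)$, and that $|C(\xi,\xi')|\le\Gamma w(\xi)w(\xi')\e^{-5ad(x,x')}$. Then for $m\ge1$, $k\ge0$,
\begin{equation}\label{tree}
\|\E^T_C(F_1;\dots;F_m;\underbrace{V;\dots;V}_k)\|_{y_1}\le(m+k)!\,C_{a,\Gamma}^{m+k}\,\e^{-a\max_id(y_i,y_1)}\,\|V\|^k\prod_i\|F_i\|_{y_i}.
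\end{equation}
The norms use the weight $w$ and rate $a$ on the left, and $3w$ and $5a$ on the right. If $m=1$, the factor $\e^{aR}$ may be omitted from the norms of both $F_1$ and the result. The plain expectation $\E_C$ is a contraction from weight $2w$ to weight $w$, with no assumption on decay.

{\rm(b)} There is $\gamma>0$, depending only on $a_0$ and $a_*$, such that $\|C\|\le\gamma$ implies these assumptions with $w=w_a$, $\Gamma=1$ and $a_0\le a\le a_*/5$. If the rate $a_*$ in $\|C\|$ is replaced by $5a_0$, this still holds for $a=a_0$.
\end{lemma}

We take $\gamma$ small and call $C$ \emph{admissible} if $\|C\|\le\gamma^2$ and $C$ does not mix $\psi_+$ with $\psi_-$. Then
\[
I_C(V)=\log\E_C\,\e^{V(\psi+\,\cdot\,)}=\sum_{k\ge1}\frac1{k!}\,\E^T_C(V;\dots;V),
\]
with the constant term dropped, is holomorphic in $C$ and in $V$ on a small ball. Every term in the odd part of $I_CV$ contains an odd factor, so the estimates also hold in the graded norms. The maps $I_C\circ I_{C'}$ and $I_{C+C'}$ have the same Taylor series, and hence agree near $V=0$.

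Insertions are described by replacing $V$ with $V+\sum_I\eta_IG^I$. Here $\eta_1,\dots,\eta_n$ are parameters of square zero and of the same parity as the inserted fields, and $\eta_I=\prod_{i\in I}\eta_i$. The anchored functionals $G^I$ keep their constant terms. They are the connected amputated Green's functions with insertions.

\begin{lemma}\label{lem:scale}
Consider the identity map from the norms with $a=a_0$ in the geometry $(\ell/L,h)$ to the norms with $a=a_*$ in the geometry $(\ell,h)$. For large $L$ its norm is at most $1$ on anchored functionals, at most $c$ on even actions, and at most $cL$ on odd actions.
\end{lemma}

\begin{proof}
A leg with $|\alpha|$ derivatives gains the factor $(a_*/a_0)^{1+|\alpha|}L^{-1/2-|\alpha|}$, and distances shrink by $L$. Each coarse net point collects at most $cL^2$ fine ones. So the part of degree $n$ of an action is multiplied by at most $c^nL^{2-n/2}$.

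This proves everything except the bound for even quadratic terms without derivatives. By $O(N)$ invariance these are superpositions of
\[
\psi_\pm(x)\cdot\psi_\pm(x')=\psi_\pm(x)\cdot\big(\psi_\pm(x')-\psi_\pm(x)\big).
\]
If the fine distance from $x$ to $x'$ is at most $L^{1/2}$, write the difference as the integral of a derivative along the segment, which gains $c/L$. Otherwise the unused part of the exponential weight gains more than that.
\end{proof}

A \emph{step} from $j+1$ to $j$ is this change of geometry followed by $I_C$ with an admissible $C$. In the graded norms its linear part has norm at most $cL^{0.1}$. We fix $L$ so that
\begin{equation}\label{lip}
\text{each step is $L^{1/5}$-Lipschitz in the graded norms on a ball of radius $\varepsilon_0(L)$.}
\end{equation}

The last lemma of this section says that integration is almost local. It is proved in appendix~\ref{app:B}.

\begin{lemma}\label{lem:loc}
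Let $\Theta,\Theta'$ be cutoff functions supported in a disc $U$, with $\Theta=1$ within distance $r\ge2$ of $\supp\Theta'$. Let $(V,C)$ and $(V',C')$ each consist of an action of small norm, at most $\varepsilon$, and an admissible covariance. The two pairs may refer to different geometries, which agree up to a factor $2$ on the doubled disc $2U$. Put
\[
\delta=\|(V-V')\circ\Theta\|+\varepsilon\|C-C'\|_{2U}+\varepsilon\e^{-r},
\]
where the subscript restricts the supremum to points of $2U$. Then, with a loss of margin:

{\rm(a)} $\|(I_CV-I_{C'}V')\circ\Theta'\|\le c\delta$.

{\rm(b)} Let $\TT,\TT'$ be the derivatives of $I_C$ at $V$ and of $I_{C'}$ at $V'$. If $\Theta'=1$ within distance $r$ of $y$, then
\[
\|\TT F-(\TT'F')\circ\Theta'\|_y\le c\|F-F'\circ\Theta\|_y+c(\delta/\varepsilon)\|F'\|_y.
\]

{\rm(c)} If for each net point $y$ the cutoff function $\Theta_y$ equals $1$ within distance $r$ of $y$, then every action satisfies $\|W\|_a\le c\sup_y\|W\circ\Theta_y\|_{ca}+c\,\e^{-r}\|W\|_{ca}$.

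Parts {\rm(a)} and {\rm(c)} also hold in the graded norms.
\end{lemma}

\section{Bounds on Green's functions with insertions}\label{sec:bounds}

In this section all geometries are flat. After each step we rescale to $\ell=1$, using $(\delta_LF)(\psi)=F(L^{-1/2}\psi(\cdot/L))$.

\subsection{Effective actions without insertions}

We construct the theory on the planes $Z=Ax$, $x\in\mr^2$, for certain complex matrices $A$. For $K\ge1$, let $\A_K$ be a neighborhood of radius $cK^{-2}$, with $c$ small, of the set of matrices
\begin{equation}\label{frames}
K'\big(1+(\kappa-1)\mathbf n\mathbf n^T\big),\qquad \tfrac12K\le K'\le2K,\quad\Re\kappa\ge\tfrac12,\quad|\kappa|\le4K,
\end{equation}
where $\mathbf n$ is a real unit vector. The set $\A_K$ is connected and contains an open set of real matrices.

We claim that $\Re\sqrt{\kappa^2x_1^2+x_2^2}\ge c|x|/K$ for real $x$. The function $(\Re\sqrt\sigma)^2=(|\sigma|+\Re\sigma)/2$ does not decrease when a positive number is added to $\sigma$. So the left side is at least $|x_1|/2$, which suffices if $|x_2|\le2|\kappa x_1|$. Otherwise the radicand has real part at least $\frac34x_2^2$.

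The same function of $\sigma$ is $1$-Lipschitz. It follows that, for large $\omega$, the function $C_*(Ax)$ is holomorphic for $A\in\A_K$ and $|\Im x|<c/(L\omega K^4)$, and that there
\begin{equation}\label{Cbound}
|C_*(Ax)|\le CK^c\,\e^{-4a_*|x|}.
\end{equation}
On the same set $C_{\rm low}(Ax)$ is holomorphic and bounded by $CK^c$.

We call a function \emph{moderate} if its derivatives, in units of $\ell$, are bounded by $(CK^c)^{1+|\alpha|}\alpha!^2$. Moderate functions are closed under products. By the Cauchy and Fa\`a di Bruno formulas, they are also closed under composition with a function that is holomorphic and bounded by $CK^c$ within distance $1/(CK^c)$ of their range. We have
\[
\sup_\alpha\ (CK^c)^{1+|\alpha|}\,\alpha!^2\,\e^{-|\alpha|^2/3}\le C'\e^{c'\log^2K}.
\]
We therefore put
\begin{equation}
h(K)=h_0\,\e^{c_1\log^2K}
\end{equation}
with $c_1$ and $h_0$ large. Then each covariance below that is $\ell^{-1}$ times a moderate function, with sufficient exponential decay, is admissible for $h\ge h(K)$. In particular this holds for $C_*(A\,\cdot)$. We define
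\[
R_A=I_{C_*(A\,\cdot)}\circ\delta_L.
\]
In this subsection, $\lesssim$ and $O(\cdot)$ allow for a factor that is a fixed power of $h$. We set $b=4\pi(N-2)$.

\begin{prop}\label{prop:traj}
There is $c_2$ with the following property. Let $h\ge h(K)$, $A\in\A_K$ and $p=(u,\nu)\in\mathbb C^2$, with $\Re u>h^{c_2}$ and $\Re\nu>c_2\log h$. Then there is a translation invariant action $V_A(p)$, holomorphic in $(A,p)$ and independent of $K$ and $h$, such that:

{\rm(i)} $\|V_A(p)\|\lesssim|u|^{-0.9}+|\e^{-\nu}|$ and $\|V_A(p)_{\rm o}\|\lesssim|\e^{-\nu}|$, in the norm with $a=a_*/5$.

{\rm(ii)} $V_A(p)=R_AV_A(p^+)$, where the holomorphic map $p\mapsto p^+$ does not depend on $A$.

{\rm(iii)} $V_{AB}(p)(\psi\circ B)=V_A(p)(\psi)$ for real $B$ with $\det B>0$, whenever both sides are defined.
\end{prop}

\begin{proof}
Write $R_AV=\TT V+\NN(V)$, with $\TT$ linear and $\NN(V)=O(\|V\|^2)$.

\medskip\noindent
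\textbf{(a) The linear part.} Since $\psi_\pm\cdot\psi_\pm=0$, the only invariant monomial of dimension $1$ is $\mathsf M$. The even ones of dimension $2$ are $\mathsf Q$ and the four monomials $\psi_\pm\cdot\partial_k\psi_\pm$. Put $\mathbf M=\det A\int\mathsf M$ and $\mathbf Q=\det A\int\mathsf Q$, and let $\mathcal K$ be the span of the integrals of the other four. Because $C_*(0)=0$, the map $\TT$ fixes $\mathbf Q$ and $\mathcal K$, and $\TT\mathbf M=L\mathbf M$.

A translation invariant action $V$ is the integral of the translates of the anchored functional $V(\vartheta\psi,\psi,\dots,\psi)$, where $\vartheta$ is a compactly supported cutoff function with $\int\vartheta=1$. Taylor expansion of this functional up to dimension $2$ defines a projection $\pi$ of the even actions onto $\mathbb C\mathbf Q\oplus\mathcal K$. The remainder has dimension at least $3$. The count in lemma~\ref{lem:scale} gives $\|\TT(1-\pi)\|\le c/L$.

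With $\mathsf N=\TT(1-\pi)$ we have $\TT^k=\pi\sum_{i<k}\mathsf N^i+\mathsf N^k$. So on even actions $\TT^k$ converges to a projection $\Pi$ onto $\mathbb C\mathbf Q\oplus\mathcal K$, and $\|\TT^k(1-\Pi)\|\le c\,2^{-k}$. In the same way, expanding up to dimension $1$, the powers $(\TT/L)^k$ converge on all translation invariant actions to a projection $\Pi_{\rm o}$ onto $\mathbb C\mathbf M$, and $\|\TT^k(1-\Pi_{\rm o})\|\le cL^{k/10}$.

\medskip\noindent
\textbf{(b) The quadratic part.} Let $V=g'\mathbf Q+\mathbf k$ with $\mathbf k\in\mathcal K$, and put $\beta=b\log L$. We claim that
\begin{equation}\label{oneloop}
\Pi\NN(V)=g'^2(\beta\mathbf Q+\mathbf k_A)+O(\|V\|^3)
\end{equation}
for some $\mathbf k_A\in\mathcal K$. Since $\TT V=V$, the second order term of $R_A^kV$ is $\sum_{i<k}\TT^i$ applied to that of $\NN(V)$. Hence the second order term in \eqref{oneloop} is the limit of $\frac1{2k}\pi\E^T(V;V)$, computed with the covariance $H_1-H_{L^{-k}}$.

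Graphs with two vertices $\mathbf k$ carry two external derivatives. Graphs with one vertex $\mathbf k$ are either quartic with an external derivative, or local, even and quadratic without a derivative, hence zero. So $\pi$ annihilates all graphs containing $\mathbf k$.

Next write $\mathsf Q=J_+^{ij}J_-^{ij}$ with $J^{ij}=\psi^i\psi^j$. A single contraction between $J^{ij}$ and $J^{kl}$ leaves
\[
\delta^{jk}J^{il}-\delta^{ik}J^{jl}-\delta^{jl}J^{ik}+\delta^{il}J^{jk}.
\]
Multiplying the expressions for $+$ and $-$ and summing over indices gives $4(N-2)\mathsf Q$. Two contractions of the same chirality leave an invariant that vanishes on constant fields. For $A=1$,
\[
\int\big(f(x^2)-f(L^{2k}x^2)\big)^2\,\frac{d^2x}{x^2}=2\pi k\log L+O(1),
\]
which gives the coefficient $\beta$. It is the same for real $A$ by a change of variables, and then for all $A\in\A_K$ by holomorphy.

\medskip\noindent
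\textbf{(c) The massless trajectory.} We solve $V^0_j=R_AV^0_{j+1}$, $j\ge0$, in the form
\[
V_j^0=\mathbf Q/u_j+\mathbf k_j+\mathbf r_j,\qquad\mathbf k_j\in\mathcal K,\quad\Pi\mathbf r_j=0,\quad u_0=u.
\]
With $n_j=|u|+j$, we work in the ball
\begin{equation}\label{ball}
|u_j-u-j\beta|\le n_j^{0.5},\qquad\|\mathbf k_j\|\le n_j^{-0.9},\qquad\|\mathbf r_j\|\le n_j^{-1.7}
\end{equation}
of a weighted sequence space. Write $\Pi\NN(V^0_i)=q_i\mathbf Q+\mathbf k_i'$. Inside the ball, the recursion is equivalent to
\begin{equation}\label{fp1}
u_j=u+\sum_{i=1}^j\frac{u_i^2q_i}{1+u_iq_i},\qquad\mathbf k_j=\sum_{i>j}\mathbf k_i',\qquad\mathbf r_j=\sum_{i>j}\TT^{i-j-1}(1-\Pi)\NN(V^0_i).
\end{equation}
By \eqref{oneloop}, we have $q_i=\beta u_i^{-2}+O(n_i^{-2.6})$ and $\mathbf k_i'=O(n_i^{-2})$. Also $\NN(V_i^0)=O(n_i^{-1.8})$. The three right sides of \eqref{fp1} are therefore
\[
u+j\beta+O(n_j^{0.4}),\qquad O(n_j^{-1}),\qquad O(n_j^{-1.8}).
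\]
So they define a holomorphic map of the ball into a concentric ball that is smaller by a factor $O(|u|^{-0.1})$. For large $c_2$, Cauchy's estimate makes it a contraction on the half ball. There is thus a unique fixed point, and it satisfies $u_1=u+\beta+O(|u|^{-0.6})$.

\medskip\noindent
\textbf{(d) The mass.} Put $V_j=V_j^0+W_j$ and $\NN_i=\NN(V^0_i+W_i)-\NN(V^0_i)$. We solve
\begin{equation}\label{fp2}
W_j=L^{-j}\e^{-\nu}\mathbf M-\sum_{i=1}^jL^{i-j-1}\Pi_{\rm o}\NN_i+\sum_{i>j}\TT^{i-j-1}(1-\Pi_{\rm o})\NN_i.
\end{equation}
The map $W_i\mapsto\NN_i$ has Lipschitz constant at most $C(\|V_i^0\|+\|W_i\|)$. So \eqref{fp2} is a contraction on a small ball for the norm $\sup_jL^{0.9j}\|W_j\|$. Its fixed point gives the only solution of $V_j=R_AV_{j+1}$ in that ball with $\Pi_{\rm o}W_0=\e^{-\nu}\mathbf M$, and it has norm $O(|\e^{-\nu}|)$. Moreover $\Pi_{\rm o}W_1=\e^{-\nu_1}\mathbf M$ with $\nu_1=\nu+\log L+O(|u|^{-0.9}+|\e^{-\nu}|)$.

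Set $V_A(p)=V_0$ and $p^+=(u_1,\nu_1)$. Uniqueness gives $V_1=V_A(p^+)$. The bounds (i) follow, with the stated margin because $V_0=R_AV_1$.

The operators $\Pi$ and $\Pi_{\rm o}$ are limits of powers of $\TT$. Hence the Picard iterates of \eqref{fp1} and \eqref{fp2}, started at the centers of the balls, do not refer to any norm and are covariant under real linear changes of variables. This gives (iii) and the independence of $K$ and $h$. It also shows that $p^+$ is the same for all real $A$ of positive determinant, and hence for all $A\in\A_K$.
\end{proof}

\noindent\textbf{Remark:} If the sums in \eqref{fp1} and \eqref{fp2} are cut off at $i=J$, they describe the flow of a bare action $g_J\mathbf Q+\mu_J\mathbf M$ from the length $L^{-J}$. The truncated maps are uniform contractions, and each of their Picard iterates converges termwise as $J\to\infty$. So $V_A(p)$ is the continuum limit of the effective actions of cutoff Gross--Neveu models.

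\medskip
We next interpolate the flow and continue it to complex scales. For $A=1$ and $0\le s\le3\log L$, let $R_s=I_{H_1-H_{\exp(-s)}}\circ\delta_{\exp s}$. Put
\[
\D=\{t\in\mathbb C:\ \Re t>-2,\ |\Im t|<2+(\Re t)_+^2\}.
\]

\begin{prop}\label{prop:flow}
For small $\mu$ and $g$ there is a holomorphic function $p(t)$ on $\D$ with $p(0)=(1/g,-\log\mu)$, $p(t+\log L)=p(t)^+$ and
\begin{equation}\label{pt}
|p(t)-p(0)-(b,1)t|\le1+(\Re t)_+/20.
\end{equation}
The actions $V(t):=V_{A=1}(p(t))$ satisfy $R_sV(t+s)=V(t)$ for real $t\ge0$.
\end{prop}

\begin{proof}
Near zero, and with margin, we have $R_sR_{s'}=R_{s+s'}$. So $R_s$ maps solutions of the recursion to solutions, and its linear part commutes with $\Pi$ and $\Pi_{\rm o}$. On $\mathbb C\mathbf Q\oplus\mathcal K$, the quadratic part of $\Pi R_s$ is bounded and additive in $s$. It is therefore $s/\log L$ times the one in \eqref{oneloop}.

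The fixed points above lie far inside their balls of uniqueness. Hence, on slightly smaller half-planes,
\[
R_sV_1(p)=V_1(\Psi_sp),\qquad\Psi_sp=p-(b,1)s+O(\epsilon(p)),\qquad\epsilon(p)=|u|^{-0.6}+|\e^{-\nu}|.
\]
The maps $\Psi_s$ are holomorphic and form a local semigroup. They are continuous in $s$, since differentiating a dilation costs one derivative and one power of the distance, which is a loss of margin.

We obtain a generator by averaging, as in \cite{BP}. Let $G(p)=\int_0^1\Psi_sp\,ds$. By Cauchy's estimate, $DG=1+O(\epsilon)$. Also $G(\Psi_sp)=\int_s^{s+1}\Psi_{s'}p\,ds'$ is differentiable in $s$. Therefore $\partial_s\Psi_sp=-\Xi(\Psi_sp)$, with the holomorphic vector field
\[
\Xi(p)=DG(p)^{-1}(p-\Psi_1p)=(b,1)+O(\epsilon(p)).
\]

Solve $p'=\Xi(p)$ along the real axis up to $\tau=\Re t$, and then vertically. As long as \eqref{pt} holds, $|u|\ge c(1/g+|t|)$ and $|\e^{-\nu}|\le C\mu\,\e^{-0.95\Re t}$ on the path. The accumulated error is then at most
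\[
C\min\big(g^{0.6}(1+\tau^2),\,(1+\tau^2)^{0.4}\big)+C\mu.
\]
For small $\mu$ and $g$ this is less than half the right side of \eqref{pt}. So the solution exists on all of $\D$. The identity $p(t+\log L)=p(t)^+$ holds for real $t$, and hence on $\D$.
\end{proof}

The action $V(t)$ is the effective action of our model at the length $\e^{-t}$, written in units of that length. We will also need it in fixed units. For a complex linear map $z$ and $\lambda=\e^{-t}$, put
\begin{equation}\label{Vz}
V^{z,\lambda}(\psi)=V_A(p(t))\big(\lambda^{1/2}\psi(\ell\,\cdot)\big),\qquad A=\ell z/\lambda.
\end{equation}
By (iii) this does not depend on $\ell>0$. By (ii),
\begin{equation}\label{tangentflow}
V^{z,\lambda}=I_C\,V^{z,\lambda/L},\qquad C(x,x')=(H_\lambda-H_{\lambda/L})(z(x-x')).
\end{equation}

\subsection{Integrating the infrared modes}

At $t=0$ the covariance $C_{\rm low}$ remains to be integrated. It is not integrable, so we first resum the mass. Write $\mathsf M=\frac12\psi\cdot\mathsf m\psi$. If $V^0$ is replaced by zero, the solution of \eqref{fp2} is the quadratic form $V^{\rm free}$ with kernel $\mu\mathsf m(1-\mu H_1\mathsf m)^{-1}$. The fixed point is Lipschitz in $V^0$, so $V(0)\to V^{\rm free}$ as $g\to0$ at fixed $\mu$.

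Absorbing $\e^{V^{\rm free}}$ into the Gaussian integral replaces $C_{\rm low}$ by
\[
C_{\rm IR}=C_{\rm low}\,(1-\mu\mathsf mS)^{-1}(1-\mu\mathsf mH_1).
\]
The expectation $\bra F\ket_0$ of an anchored functional at $t=0$ is the constant term of $\partial_\eta I_{C_{\rm IR}}(V(0)-V^{\rm free}+\eta F)$. For a functional at $t=j\log L$, we define $\bra F\ket_j$ by first applying the linearized steps down to $t=0$.

\begin{lemma}\label{lem:IR}
There is $h_1$, depending only on $L$ and $\omega$, such that the following holds for small $\mu$ and for $g$ small depending on $\mu$. The expectations are well defined. In units of $L^{-j}$, the functions $W_n=\bra\psi(x_1)\cdots\psi(x_n)\ket_j$ extend holomorphically to $|\Im x_i|<1/(8L\omega)$, and there $|W_n|\le C_jh_1^n$.
\end{lemma}

\begin{proof}
In momentum space $\hat C_{\rm low}=\varphi\hat S$, where $\varphi$ is the Fourier transform of $-f'(x^2)/\pi$. This radial function is analytic in a strip, is $O(\e^{-|k|/2\omega})$ there, and equals $1$ at $k=0$. So $\hat H_1=(1-\varphi)\hat S$ is analytic and bounded.

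The entries of $\hat S(1-\mu\mathsf m\hat S)^{-1}$ are polynomials divided by $k^2+4\pi^2\mu^2$. For real $k$ they are $O(1/|k|)$, uniformly in $\mu$. Hence $C_{\rm IR}$ decays exponentially, at a rate depending on $\mu$, and $\int|\hat C_{\rm IR}|\,\e^{|k|/3\omega}\,d^2k$ is bounded uniformly in $\mu$. Similarly $|\hat C_*|\le C\e^{-|k|/2L\omega}$.

Now admit legs $\psi(x)$ at complex points of the strip, with the same weight as real legs without derivatives. The Fourier integrals give Gram representations of $C_*$ and $C_{\rm IR}$. These satisfy the assumptions of lemma~\ref{lem:int}(a) for the weight $w_1$ in a geometry $(1,h_1/3)$, with $h_1$ independent of $\mu$. Since $h_0\ge h_1$, the actions $V(t)$ are small in that geometry. For small $g$, so is $V(0)-V^{\rm free}$, relative to the $\mu$-dependent constant in \eqref{tree}. Apply that lemma $j+1$ times, with $m=1$ and without the factor $\e^{aR}$. The resulting series of holomorphic functions converges uniformly and has the stated bound.
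\end{proof}

By linearity, $\bra F\ket_j$ is obtained by evaluating the part of $F$ of degree $n$ on $W_n$, and summing over $n$.

\subsection{One insertion}

Let $\B$ be the space of functionals anchored at $0$ in the geometry $(1,h_0)$. Let $\PP_D\subset\B$ be the span of the monomials at $0$ of dimension at most $D$. Let $\TT(t):\B\to\B$ be the derivative of $R_{\log L}$ at $V(t+\log L)$.

\begin{defn}
A local field of dimension at most $D$ is a family $\O(t)\in\B$, $t\ge0$, which solves the linearization of $R_sV(t+s)=V(t)$ and satisfies $\|\O(t)\|=O(\e^{(D+1/4)t})$. These fields form the space $\F_D$. Fields at other points are obtained by translation.
\end{defn}

For any real $t\ge0$, a local field is determined by the sequence $\O(t+j\log L)$, $j\ge0$. Every solution of the discrete linearized flow with the required growth arises in this way.

\begin{lemma}\label{lem:fields}
Let $D<d<D+\frac12$. There are a projection $\Pi_D$ onto $\PP_D$, an integer $j_D$ and a constant $C$ such that the following holds for all $t\in\D$, with $\TT_j=\TT(t+j\log L)$.

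{\rm(a)} For each $P\in\PP_D$ there is a unique sequence with $\O_j=\TT_j\O_{j+1}$, $\Pi_D\O_{j_D}=P$ and $\|\O_j\|=O(L^{dj})$. It is holomorphic in $t$, and $\|\O_j\|\le CL^{dj}\|P\|$.

{\rm(b)} Let $F\in\B$, $J\ge j_D$ and $F_j=\TT_j\cdots\TT_{J-1}F$. Then one of these sequences satisfies
\[
\|F_j-\O_j\|\le CL^{-d(J-j)}\|F\|\qquad(0\le j\le J).
\]
\end{lemma}

\begin{proof}
Let $\TT_\infty=\E_{C_*}\delta_L$ be the linearization at $V=0$. Then
\[
\TT_\infty^k=\E_{-C_{\rm low}}\,\delta_L^k\,\E_{C_{\rm low}}.
\]
The Fourier integral gives a Gram representation of $C_{\rm low}$, so each outer factor costs only a factor $2$ in the leg weight.

Let $\pi_D$ be the Taylor expansion at $0$ up to dimension $D$. By Taylor's formula, $(1-\pi_D)F$ is a superposition of products of legs of total dimension at least $D+\frac12$. So $\delta_L^k(1-\pi_D)$ has norm at most $C_DL^{-k(D+1/2)}$, even when the leg weight is multiplied by $4$.

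Put $\Pi_D=\E_{-C_{\rm low}}\pi_D\E_{C_{\rm low}}$. This projection commutes with $\TT_\infty$. On its range $\PP_D$ we have $\|\TT_\infty^{-k}\|\le CL^{kD}$, and on its kernel $\|\TT_\infty^k\|\le CL^{-k(D+1/2)}$.

The rest is the usual perturbation argument for a dichotomy \cite{Coppel}. Give sequences $(X_j)_{j\ge j_D}$ the norm $\sup_jL^{-dj}\|X_j\|$. In this space, the problem $X_j=\TT_\infty X_{j+1}+b_j$, $\Pi_DX_{j_D}=P$ has the unique solution
\[
X_j=\TT_\infty^{j_D-j}P-\sum_{j_D\le i<j}\TT_\infty^{i-j}\Pi_Db_i+\sum_{i\ge j}\TT_\infty^{i-j}(1-\Pi_D)b_i,
\]
which depends boundedly on $P$ and $b$. By \eqref{pt} and prop.~\ref{prop:traj}, $\|\TT_j-\TT_\infty\|\to0$ uniformly on $\D$. For large $j_D$, a Neumann series gives the same conclusion with $\TT_j$ in place of $\TT_\infty$.

Taking $b=0$ proves (a). For (b), take $P=0$, $b_J=F$ and all other $b_j=0$. Then $\O_j=F_j-X_j$, with $F_j=0$ for $j>J$, solves the homogeneous equation. The finitely many steps below $j_D$ only change $C$.
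\end{proof}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item By (a), $\dim\F_D=\dim\PP_D$. The solution spaces for different $d$ are nested and have equal dimension, so they coincide. Thus $\|\O(t)\|=O(\e^{(D+\epsilon)t})$ for $\O\in\F_D$. For the same reason, $\F_D$ is unchanged if $h_0$ is replaced by any larger constant for large $t$.
\item If $F\in\PP_D$ in (b), the proof gives $\|\O_J-F\|\le\frac12\|F\|$ for large $j_D$. So $F\mapsto\O$ is a bijection onto $\F_D$. Together with remark~1, this shows that each local field is the limit, as $J\to\infty$, of bare polynomials inserted at the length $L^{-J}$. In particular $\F_{1/2}$ is spanned by the identity and the basic fields.
\item For a monomial $P\in\PP_D$ we denote by $\O^{[t]}_P$ the sequence in (a), with $d=D+\frac14$. We regard $D$ as part of the label $P$. For real $t\ge0$ these sequences form a basis of $\F_D$. A fixed element of $\F_D$ has coordinates $O(\e^{(D+\epsilon)t})$ in that basis.
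\end{enumerate}

\subsection{Several insertions}

The next lemma holds for arbitrary geometries.

\begin{lemma}\label{lem:multi}
Consider steps $J\ge j\ge j_1$ with geometries $(L^{-j}\ell,h)$, admissible covariances and actions of norm at most $\varepsilon_0$. Let $x_1,\dots,x_n$ have mutual distances at least $\delta$ at step $j_1$. Assume that $\|G_j^{\{i\}}\|_{x_i}\le b_iL^{m(j-j_1)}$ and that $G^I_J=0$ for $|I|\ge2$. Then for $|I|\ge2$ and $i\in I$,
\[
\|G^I_j\|_{x_i}\le C\,\e^{-c_n\diam_j(I)}\prod_{k\in I}b_k.
\]
Here $\diam_j(I)$ is the diameter of $\{x_k:k\in I\}$ at step $j$, and $C$ depends only on $n,m,\delta$ and $L$. If the actions and the $G^{\{i\}}_j$ do not depend on $J$, then $G^I_j$ converges as $J\to\infty$.
\end{lemma}

\begin{proof}
We use induction on $|I|$. The functional $G^I_j$ is the linearized step applied to $G^I_{j+1}$, plus a source. The source is a sum, over partitions of $I$ into at least two blocks $I'$, of terms multilinear in the $G_{j+1}^{I'}$.

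The induction hypothesis gives decay within each block, and \eqref{tree} gives decay between blocks. So the source is at most $CL^{nm(j-j_1)}\e^{-2c_n\diam_j(I)}\prod b_k$, after decreasing $c_n$. The linearized steps are uniformly bounded, and $\diam_{j+1}=L\diam_j$. Summing the sources over the steps proves both claims.
\end{proof}

Apply this to local fields at distinct points, and let $J\to\infty$. Let $X_j$ be the coefficient of $\eta_1\cdots\eta_n$ in $\exp\sum_I\eta_IG^I_j$. This is the full amputated function, and it follows the linearized flow. The correlation function of the fields is defined to be $\bra X_j\ket_j$. It is independent of $j$ and translation invariant.

We now fix the objects that enter the OPE. Let $j_0\ge0$ and $t_0=j_0\log L$. Choose once and for all a basis of $\F$, and enumerate it. Let $\Y_k=\Y_k(j_0)$ be the set of products of at most $k$ fields, taken from the first $k$ basis elements, at points with
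\[
2L^{-j_0}\le|y_i|\le k,\qquad|y_i-y_l|\ge1/k\quad(i\ne l).
\]
For monomials $P_i$ and points $\hat x_i$ with $|\hat x_i|\le\frac12$ and mutual distances at least $\delta$, put
\begin{equation}\label{Xs}
X(s)=\prod_{i=1}^n\O^{[t_0+s]}_{P_i}\big(\e^{-t_0-s}\hat x_i\big),\qquad s\ge0.
\end{equation}

\begin{prop}[Asymptotic OPE]\label{prop:asym}
Let $d<D+\frac12$. For each $s$ and $(\hat x_i)$ there is $\O\in\F_D$ such that, for all $k$ and all $Y\in\Y_k$,
\[
|\bra X(s)Y\ket-\bra\O(0)Y\ket|\le C\e^{-ds}.
\]
Here $\O(0)$ is the field at the origin, and $C$ depends only on $j_0,D,d,\delta,k$ and the $P_i$.
\end{prop}

\begin{proof}
We may assume $d>D$. Let $J=\lfloor(t_0+s)/\log L\rfloor$. If $J<j_D$, take $\O=0$. Otherwise note that at step $J$ the points of $X(s)$ are at distances of order one. By lemma~\ref{lem:multi}, the full amputated function $X_J$ is bounded in $\B$. Let $\O$ be given by lemma~\ref{lem:fields}(b) for $F=X_J$. It does not depend on $Y$, and its coordinates in $\F_D$ are at most $C^J$.

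At step $J$, the connected functions that involve both an inner point and a spectator are at most $C^J\exp(-c'L^{J-j_0})$, by lemma~\ref{lem:multi}. This holds both for $X(s)Y$ and for $\O(0)Y$. Each step acts on the $G^I$ by a polynomial map with bounded coefficients. So dropping these mixed functions changes the correlation functions by an amount of the same form, which is $O(\e^{-ds})$.

What remains of the difference is the correlation function of $Y$ with the single insertion $X_J-\O_J$, placed at step $J$. At step $j$ this insertion has norm at most $CL^{-d(J-j_0)}L^{d(j-j_0)}$. Lemma~\ref{lem:multi} with $j_1=j_0$, followed by lemma~\ref{lem:IR}, bounds the result by $CL^{-d(J-j_0)}$.
\end{proof}

\section{Bounds at complex distances}\label{sec:complex}

This section proves the main estimate of the paper.

\begin{prop}\label{prop:complex}
There are $T_0,c_3>0$, depending only on $N$, such that for $Y\in\Y_k$ the function $s\mapsto\bra X(s)Y\ket$ extends holomorphically to
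\[
\mathcal U=\{s:\ \Re s>T_0,\ |\Im s|<c_3\,\Re s\,\log^2\Re s\}.
\]
It is bounded there by a constant that depends only on $j_0,\delta,k$ and the $P_i$.
\end{prop}

We write $s=T+\zeta$ with $T>T_0$ real, and continue in $\zeta$. Lengths are measured in units of $\e^{-t_0}$, so that $t=t_0-\log\lambda$ in \eqref{Vz}, and the spectators lie in $|x|\ge2$. Until section~\ref{sec:real}, all bounds are uniform in $T$ and $\zeta$.

\subsection{The contour and its covariances}

Put $\tau=-\log|x|$. Let $q(\tau)\ge0$ be $\log^2\tau$ multiplied by fixed Gevrey cutoffs in $\tau/\tau_0$ and $\tau/T$, so that $q=\log^2\tau$ on $[2\tau_0,T/2]$ and $\supp q\subset[\tau_0,3T/4]$. For $T>T_0:=8\tau_0$ we have $v_T:=\int q\ge c_3T\log^2T$. The contour is
\begin{equation}\label{contour}
z(x)=\e^{-\zeta\phi(\tau)}x,\qquad\phi(\tau)=\frac1{v_T}\int_{-\infty}^\tau q,\qquad|\Re\zeta|<1,\quad|\Im\zeta|<v_T.
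\end{equation}
It is the identity near the spectators, and multiplication by $\e^{-\zeta}$ near the origin.

Let $\varrho(x)$ be a nondecreasing function of $|x|$, equal to $\e^{-T}$ for $|x|\le\e^{-T}$, to $|x|$ for $2\e^{-T}\le|x|\le\frac12$, and to $1$ for $|x|\ge1$, with fixed Gevrey interpolations. With the line element $|dx|/\varrho$, the plane becomes a flat exterior joined by a cylinder of length about $T$ to a flat cap. Put
\[
K=1+q,\qquad h=h(K),\qquad\ell_j=L^{-j}\varrho,\qquad\lambda_j=\e^{-\zeta\phi}\,\ell_j/K.
\]
For large $\tau_0$, the functions $\log K$ and $\log h$ vary slowly in $\tau$. So $(\ell_j,h)$ is a geometry for each $j\ge0$, with constants independent of $T$ and $j$. With $\mathbf n=x/|x|$, the matrix
\[
A(x):=\ell_j\,Dz/\lambda_j=K\big(1+\zeta\phi'(\tau)\,\mathbf n\mathbf n^T\big)
\]
has the form \eqref{frames} with $|\kappa|\le2K$.

Let $\chi_0$ be a Gevrey cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Let $\chi(x,x')$ be the product of $\chi_0\big(c_4K(x)^{c_4}|x-x'|/\varrho(x)\big)$ and the same expression with $x$ and $x'$ exchanged, where $c_4$ is large. Writing $Z=z(x)-z(x')$, we define
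\[
H^0=S(Z)f(Z^2),\qquad H^j=S(Z)\,f\Big(\frac{Z^2}{\lambda_j(x)\lambda_j(x')}\Big)\,\chi(x,x')\quad(j\ge1),
\]
and $C_j=H^j-H^{j+1}$. The factor $\chi$ keeps the argument of $f$ from winding around its branch point. Only $S$, which is single valued, and $f(Z^2)$, whose argument stays near the positive axis, connect distant turns of the spiral.

For $y\in\mr^2$ and $j\ge1$, the \emph{tangent action} is $V^y_j=V^{Dz(y),\lambda_j(y)}$. The \emph{tangent covariance} $C_j^y$ is the corresponding covariance in \eqref{tangentflow}, so that $V^y_j=I_{C^y_j}V^y_{j+1}$. We put $b_j(y)=L^{-3j/4}\varrho(y)$, which is $L^{j/4}$ in the units of step $j$.

\begin{lemma}\label{lem:cov}
The covariances $C_j$ are holomorphic in $\zeta$. For $j\ge1$ they are admissible in the geometry $(\ell_j,h)$. The same holds for $C_0$, with the rate $5a_0$ in place of $a_*$.

For $j\ge1$ we have $\|C_j-C_j^y\|\le L^{-j/2}$ on the disc $|x-y|\le20b_j(y)$. If $y$ lies in the cap $|x|\le\e^{-T}$ or in the exterior $|x|\ge1$, then $\|C_j-C_j^y\|\le C\e^{-cL^j}$ on that whole region.
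\end{lemma}

\begin{proof}
Let $j\ge1$, $\lambda=\lambda_j(x)$ and $\lambda'=\lambda_j(x')$. Then
\[
C_j=\frac{\chi}{\sqrt{\lambda\lambda'}}\,C_*\Big(B\,\frac{x-x'}{\ell_j(y)}\Big),\qquad B=\frac{\ell_j(y)}{\sqrt{\lambda\lambda'}}\int_0^1Dz\big(x'+\sigma(x-x')\big)\,d\sigma.
\]
The matrix $B$ does not depend on $j$. It equals $A(y)$ at $x=x'=y$, and it is moderate in units of $\varrho(y)$. For large $c_4$ it stays well inside $\A_{K(y)}$ when $x$ and $x'$ are within $4\varrho/(c_4K^{c_4})$ of $y$. By \eqref{Cbound}, $\ell_jC_j$ is then moderate with the required decay. So $C_j$ is admissible.

Suppose that $20b_j(y)\le\varrho/(4c_4K^{c_4})$. Then $\chi=1$ on the disc, and $B-A(y)$ is $L^{-3j/4}$ times a moderate function. So $\ell_j(C_j-C_j^y)$ is $L^{-3j/4}$ times a moderate, decaying function. In the opposite case $L^{3j/4}\le CK^c$, and the same is true of $\ell_jC_j$ and $\ell_jC^y_j$ separately.

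In the cap and the exterior, the only difference between $C_j$ and $C_j^y$ is the factor $\chi$. It equals $1$ up to the distance $cL^j$ in the units of step $j$, which gives the last claim.

For $j=0$ we write, with $\lambda=\lambda_1(x)$ and $\lambda'=\lambda_1(x')$,
\[
C_0=\chi\Big[\frac1{\sqrt{\lambda\lambda'}}\,C_{\rm low}\Big(\frac Z{\sqrt{\lambda\lambda'}}\Big)-C_{\rm low}(Z)\Big]+(1-\chi)\,S(Z)f(Z^2).
\]
We have $|z(x)-x|\le C\e^{-\tau_0}$. So $C_{\rm low}(Z)$ and $f(Z^2)$ are evaluated well inside their strips of analyticity, and $f(Z^2)=O(\e^{-|x-x'|})$. The first term is treated as before.

For the second term we need a lower bound on $Z_\pm$. The modulus $|z_\pm(x)|$ is a function of $|x|$ whose derivative lies between two positive constants. So $|Z_\pm|\ge c\,\big||x|-|x'|\big|$. If $\big||x|-|x'|\big|$ is less than a small multiple of $|x-x'|/K$, then the two values of $\e^{-\zeta\phi}$ differ by $O\big(K\big||x|-|x'|\big|/|x|\big)$, and this gives $|Z_\pm|\ge c|x-x'|$. Hence
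\[
|Z_\pm|\ge c|x-x'|/K
\]
in all cases, and the factor $K$ is not needed if the radii differ by more than a factor $2$.

It follows that $\sqrt{\varrho\varrho'}$ times the second term is moderate in each variable, with the decay factor
\[
\sqrt{\varrho\varrho'}\,\e^{-|x-x'|}/(\varrho+\varrho'),\qquad\varrho=\varrho(x),\quad\varrho'=\varrho(x').
\]
Since $d(x,x')\le c(1+|\log(\varrho/\varrho')|+|x-x'|)$, this is at most $c\,\e^{-5a_0d(x,x')}$ for small $a_0$.
\end{proof}

\subsection{The effective action on the contour}

The tangent action $V_j^y$ belongs to the scale
\[
t=t_0+j\log L+\log(K/\varrho)+\zeta\phi.
\]
Put $\tau'=\min(\tau_+,T)$. Then $\Re t\ge j\log L+\tau'-2$. Also $|\Im t|\le\tau'\log^2\tau'$ for $\tau\ge\tau_0$, and $\Im t=0$ otherwise. So $t$ lies well inside $\D$.

Here is where asymptotic freedom enters. By \eqref{pt},
\[
\Re u\ge c\,(1/g+\tau'),\qquad|\e^{-\nu}|\le C\mu\,L^{-0.95j}\e^{-0.95\tau'},
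\]
whereas every fixed power of $h$ grows only like $\exp O((\log\log\tau')^2)$. Hence prop.~\ref{prop:traj} applies at every $y$, once $\mu$ and $g$ are small. Moreover, the graded norm of $V_j^y$ in the flat geometry $(\ell_j(y),h(y))$ is at most $\varepsilon h^{-c}$ with margin. Here $c$ is any fixed exponent, and $\varepsilon\to0$ as $\mu,g\to0$.

On the disc $|y'-y|\le20b_j(y)$, the parameters $A$, $t$ and $\log\lambda$ in \eqref{Vz} have gradient $O(K^c/\varrho)$. Cauchy's estimate in these parameters gives
\begin{equation}\label{vary}
\|V_i^{y'}-V_i^y\|\le C\varepsilon L^{-j/2}\qquad(i=j,\ j+1).
\end{equation}
All norms of actions in this subsection are graded.

We glue the tangent actions together. Let $\Theta_y$ be a cutoff function equal to $1$ for $|x-y|\le b_j(y)$ and to $0$ for $|x-y|\ge2b_j(y)$. Define, degree by degree,
\[
U_j(\psi)=\sum_{y\in\,\text{net at step }j}V_j^y(\vartheta_y\psi,\Theta_y\psi,\dots,\Theta_y\psi).
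\]
This is holomorphic in $\zeta$, and $\|U_j\|\le C\varepsilon$ with margin.

\begin{lemma}\label{lem:stab}
For $J\ge2$ put $V_J=U_J$, and $V_j=I_{C_j}V_{j+1}$ for $1\le j<J$. Then $\|V_j-U_j\|\le C\varepsilon L^{-j/2}$, uniformly in $J$.
\end{lemma}

\begin{proof}
Let $\Theta$ be a cutoff function equal to $1$ for $|x-y|\le4b_j(y)$ and supported in $|x-y|\le5b_j(y)$. We claim that
\begin{equation}\label{close}
\|(U_i-V_i^y)\circ\Theta\|\le C\varepsilon L^{-j/2}\qquad(i=j,\ j+1).
\end{equation}
Only net points $y'$ within $6b_j(y)$ of $y$ contribute to $U_i\circ\Theta$. For these, replace $V_i^{y'}$ by $V_i^y$, using \eqref{vary}. Then remove the factors $\Theta_{y'}$. This affects only terms whose legs are spread over a distance of at least $cL^{i/4}$, so it costs $C\varepsilon\exp(-cL^{i/4})$. The sum over $y'$ is now $V_i^y\circ\Theta$, which proves \eqref{close}.

Apply lemma~\ref{lem:loc}(a) to $(U_{j+1},C_j)$ and $(V^y_{j+1},C_j^y)$, with $\Theta'=\Theta_y$. By lemma~\ref{lem:cov}, \eqref{tangentflow} and \eqref{close}, we get
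\[
\|(I_{C_j}U_{j+1}-U_j)\circ\Theta_y\|\le C\varepsilon L^{-j/2}
\]
for every $y$. Lemma~\ref{lem:loc}(c) gives the same bound without $\Theta_y$. By \eqref{lip},
\[
\|V_j-U_j\|\le L^{1/5}\|V_{j+1}-U_{j+1}\|+C\varepsilon L^{-j/2},
\]
as long as the actions stay in the ball of radius $\varepsilon_0$. Since $L^{1/5-1/2}\le\frac12$ and $\varepsilon$ is small, the claim follows by downward induction on $j$.
\end{proof}

\subsection{Insertions on the contour}\label{sec:ins}

Place the inner fields at the points $\e^{-T}\hat x_i$ of the cap, and the spectators at their positions in the exterior. Let $y$ be any one of these points. The tangent action is constant on the disc of radius $\varrho(y)/4$ around $y$.

Let $\O_j$ be the corresponding solution of the flat linearized flow, translated to $y$ and written in fixed units as in \eqref{Vz}. For an inner point it is the sequence $\O^{[t_0+T+\zeta]}_{P_i}$, and for a spectator it is the given local field. By lemma~\ref{lem:fields}, it is holomorphic in $\zeta$, and $\|\O_j\|_y\le CL^{mj}$ with margin, for some $m$.

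Put $r_j=(1-2^{-j})\varrho(y)/8$. Let $\Theta_j$ be a cutoff function equal to $1$ for $|x-y|\le r_j$ and to $0$ for $|x-y|\ge(r_j+r_{j+1})/2$. At step $J$ we insert $G_J=\O_J\circ\Theta_J$, and we set all $G^I_J$ with $|I|\ge2$ to zero.

In the units of step $j$, the function $\Theta_{j+1}$ equals $1$ within distance $c(L/2)^j$ of $\supp\Theta_j$. Let $e_j=\|(V_j-V_j^y)\circ\Theta_j\|$. The argument for \eqref{close} gives $e_J\le C\exp(-cL^{J/4})$, since the error \eqref{vary} is now absent. Lemmas~\ref{lem:loc}(a), \ref{lem:cov} and~\ref{lem:stab} give
\[
e_j\le Ce_{j+1}+C\exp(-cL^{j/2}).
\]
So $e_j\le C\exp(-cL^{j/4})$ for all $j$. By lemma~\ref{lem:loc}(b), the quantity $e_j'=\|G_j-\O_j\circ\Theta_j\|_y$ satisfies $e'_j\le Ce'_{j+1}+CL^{mj}\exp(-cL^{j/4})$, with $e'_J=0$. Therefore
\begin{equation}\label{insclose}
\|G_j-\O_j\circ\Theta_j\|_y\le C\exp(-cL^{j/4}),
\end{equation}
uniformly in $J$. In particular $\|G_j\|_y\le CL^{mj}$.

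Lemma~\ref{lem:multi} now bounds all $G^I_1$. One more step, with the covariance $C_0$ and $a=a_0$, bounds all $G^I_0$. Form the full amputated function from the $G_0^I$. Its norm without the factor $\e^{aR}$ is bounded, by submultiplicativity.

Evaluate its part of degree $n$ on $W_n(z(x_1),\dots,z(x_n))$, where $W_n$ is taken from lemma~\ref{lem:IR} with $j=j_0$, and sum over $n$. Call the result $F_J(\zeta)$. For large $\tau_0$ the contour lies in the strip $|\Im z|<1/(16L\omega)$. So these test functions are $C_{j_0}h_1^n$ times functions that are moderate in each variable. Since $h_0$ was chosen after $h_1$, their derivatives are bounded by $C_{j_0}\prod_iw_{a_0}(\xi_i)$. We conclude that
\begin{equation}\label{FJ}
F_J\ \text{is holomorphic on the rectangle in \eqref{contour}, and }|F_J|\le C,
\end{equation}
with $C$ independent of $J$ and $T$.

\subsection{Real dilations}\label{sec:real}

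\begin{lemma}\label{lem:real}
For real $\zeta\in(-1,1)$ we have $\lim_{J\to\infty}F_J(\zeta)=\bra X(T+\zeta)Y\ket$.
\end{lemma}

\begin{proof}
Constants may now depend on $T$. The map $z$ is a diffeomorphism of $\mr^2$ with bounded distortion, and we use $z(x)$ as the coordinate. Then $H^0$ is the flat covariance $H_1$, and in total we have integrated $H_1-H^J$. We integrate the same covariance in a second way. First we integrate
\[
C'=H_{L^{1-J}}-H^J,
\]
and then we perform the flat steps from the length $L^{1-J}$ to the length $1$.

\medskip\noindent
\textbf{(a) The action.} We have $c_TL^{-J}\le\lambda_J\le\e L^{-J}$. So $C'$ is admissible in a flat geometry $(L^{1-J},h_T)$, with $h_T$ independent of $J$. For large $J$, prop.~\ref{prop:traj} can be applied with this larger field size. By \eqref{pt}, the graded norms of $U_J$ and of all $V_J^y$ in this geometry tend to zero as $J\to\infty$, uniformly in $t_0\ge0$. There is enough margin, because $\ell_J\le L^{-J}$.

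Within distance $5b_J(y)$ of $y$, the map $z$ differs from its affine approximation by $O(L^{-J/2})$ in units of $L^{-J}$, together with its derivatives. Displacing the legs of a functional by this amount costs one derivative, which is a loss of margin, and gains the factor $L^{-J/2}$.

Now use \eqref{close} and prop.~\ref{prop:traj}(iii). Near $z(y)$, the action $U_J$ is within $O(L^{-J/2})$ of the flat action at the length $\lambda_J(y)$. Likewise $C'$ is within $O(L^{-J/2})$ of $H_{L^{1-J}}-H_{\lambda_J(y)}$. By prop.~\ref{prop:flow}, applied a bounded number of times, these flat data integrate to the flat action at the length $L^{1-J}$, whatever $y$ is.

Lemma~\ref{lem:loc}(a) and (c) show that $I_{C'}U_J$ is within $O(L^{-J/2})$ of that flat action. By \eqref{lip}, the error at each later step is at most $CL^{-J/2}L^{J/5}$. So the second procedure is well defined for large $J$, uniformly in $t_0\ge0$, and its actions converge to those of the flat model.

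\medskip\noindent
\textbf{(b) The insertions.} Near each insertion point, $z$ is linear and the data at step $J$ are flat up to $C\exp(-c_TL^{J/4})$. By remark~1 after lemma~\ref{lem:fields}, the norm of $\O_J$ grows at most like a power of $L^J$ also for the field size $h_T$. So the argument of section~\ref{sec:ins} applies to the second procedure. It gives \eqref{insclose} for all large $j$, with constants depending on $T$ but not on $J$. Lemma~\ref{lem:multi} gives a bound of the same form for the $G_j^I$ with $|I|\ge2$.

Fix a large $j$ and let $J\to\infty$. By (a), the finitely many steps from $j$ to $0$ converge to the flat ones. So the $G^I_0$ differ in the limit from those of the flat model by at most $C^j\exp(-c_TL^{j/4})$. Since $j$ is arbitrary, they converge to them.

\medskip\noindent
\textbf{(c) The two procedures agree.} Fix a large $J$ and the functionals inserted at step $J$. Let $t_0$ vary over $[0,\infty)$ in the definition of $U_J$. Both procedures are compositions of holomorphic maps, and by lemma~\ref{lem:stab} and (a) they stay inside the domains of these maps for all $t_0$. So both results are real analytic in $t_0$.

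As maps of the initial action, the two procedures have the same Taylor series at zero, because they integrate the same total covariance. Also $U_J\to0$ as $t_0\to\infty$. So the results agree for large $t_0$, and hence for all $t_0$.

\medskip
In the coordinate $z(x)$, the last operation in the definition of $F_J$ is just $\bra\,\cdot\,\ket_{j_0}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of prop.~\ref{prop:complex}]
By \eqref{FJ}, lemma~\ref{lem:real} and Vitali's theorem, $\bra X(s)Y\ket$ extends to the rectangle $|\Re s-T|<1$, $|\Im s|<v_T$, with a bound independent of $T$. If two of these rectangles overlap, their intersection is connected and meets the real axis, so the extensions agree. The rectangles cover $\mathcal U$.
\end{proof}

\section{Proof of thm.~\ref{thm1}}\label{sec:pf1}

Given $\rho$, let $j_0$ be the least integer with $2L^{-j_0}\le\rho$. By translation invariance we may take $x_n=0$.

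\subsection{A norm on operator products}

Consider the bounds in props.~\ref{prop:asym} and~\ref{prop:complex}, and the bounds on $\bra\O(0)Y\ket$ for the elements $\O$ of the fixed basis of $\F$. Each is a sequence of constants indexed by $k$. If $d$ and $\delta$ are restricted to rational values, there are only countably many such sequences, even when $j_0$ varies. By a diagonal argument there is an increasing positive function $\mathsf w(k)$ such that each of them is $O(\mathsf w(k))$. Put
\begin{equation}\label{weights}
\|X\|_{j_0}=\sup_k\sup_{Y\in\Y_k(j_0)}\frac{|\bra XY\ket|}{\mathsf w_{j_0}(k)},\qquad\mathsf w_{j_0}(k)=\mathsf w\big(\lceil(1+2^{-j_0})k\rceil\big).
\end{equation}
The dependence of the weights on $j_0$ will be used in section~\ref{sec:pf2}.

Let $\mathcal X$ be the Banach space of all functions of $Y$ for which this norm is finite. We identify an operator product $X$ with the function $Y\mapsto\bra XY\ket$. Let $E_D\subset\mathcal X$ be the image of $\F_D$.

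By prop.~\ref{prop:complex}, $X(s)$ extends to a function from $\mathcal U$ to $\mathcal X$, bounded by some $M$. It is holomorphic in each coordinate, and hence holomorphic. By prop.~\ref{prop:asym},
\begin{equation}\label{asymdist}
\dist(X(s),E_D)\le C_{D,d}\,\e^{-ds}\qquad(s>T_0,\ d<D+\tfrac12).
\end{equation}
We have no control over the growth of $C_{D,d}$ with $D$. The next lemma shows that none is needed.

\subsection{Completeness}

\begin{lemma}\label{lem:PL}
There is $w_0$, depending only on $N$ and $\theta$, such that for all $D$ and all real $s\ge w_0/\theta$,
\[
\dist(X(s),E_D)\le M\,\e^{-D(\theta s-w_0)}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(w)=w+\gamma_1w/\log w$ with $\gamma_1=64/c_3$. We claim that $\Phi$ maps the half-plane $\Re w\ge w_0$ into $\mathcal U$ if $w_0$ is large. For $w=R\e^{i\alpha}$ with $|\alpha|<\pi/2$,
\[
\Re\Phi(w)\ge R\cos\alpha+\frac{\gamma_1R\,\alpha\sin\alpha}{\log^2R+\alpha^2}.
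\]
For large $R$ this is at least $\gamma_1R/(4\log^2R)$, by the first term if $|\alpha|\le\pi/4$ and by the second otherwise. Then $\log\Re\Phi\ge\frac12\log R$, and so
\[
c_3\,\Re\Phi\,\log^2\Re\Phi\ge4R>|\Im\Phi|.
\]
Also $\Re\Phi\ge w_0>T_0$. This proves the claim. We take $w_0$ so large that, in addition, $w\le\Phi(w)\le w/\theta$ for real $w\ge w_0$.

Let $\Lambda$ be a linear functional on $\mathcal X$ of norm at most $1$ that vanishes on $E_D$. Put
\[
F(w)=\e^{D(w-w_0)}\,\Lambda\big(X(\Phi(w))\big).
\]
This function is of exponential type in the half-plane, and it is bounded by $M$ on the boundary line. By \eqref{asymdist} it is bounded on the real axis. The Phragm\'en--Lindel\"of theorem, applied to the two quadrants, shows that it is bounded. Applied once more, to the half-plane, it gives $|F|\le M$.

For real $s=\Phi(w)$ we have $w\ge\theta s$. Taking the supremum over $\Lambda$ proves the lemma.
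\end{proof}

\subsection{The basis and the coefficients}

Let $n_D=\dim E_D$. Counting monomials gives
\[
n_D\le\e^D\prod_{k\ge0}\big(1+\e^{-k-1/2}\big)^{2N(k+1)}=C\e^D.
\]
Choose an Auerbach basis of $E_D$, and extend its coordinate functionals to functionals $\Lambda_{D,i}$ of norm $1$ on $\mathcal X$. Then $\|X\|\le\sum_i|\Lambda_{D,i}(X)|$ for $X\in E_D$. Define a positive semidefinite inner product on $\mathcal X$ by
\[
(X,X)=\sum_D\frac{2^{-2D-1}}{n_D}\sum_{i=1}^{n_D}|\Lambda_{D,i}(X)|^2.
\]
It satisfies
\begin{equation}\label{equiv}
(X,X)^{1/2}\le\|X\|\quad\text{on }\mathcal X,\qquad\|X\|\le C\e^{2D}(X,X)^{1/2}\quad\text{on }E_D.
\end{equation}
So the orthogonal projection $\mathsf P_D$ onto $E_D$ is well defined, and its norm on $\mathcal X$ is at most $C\e^{2D}$.

Apply the Gram--Schmidt procedure in order of increasing dimension. This gives an adapted basis $(\O_B)$ of $\F$ whose nonzero images in $\mathcal X$ are orthonormal. Some basis fields may have image zero, as happens for fields that vanish by the equations of motion. Define
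\begin{equation}\label{coef}
\C^B_{A_1\dots A_n}(x_1,\dots,x_n;\rho)=(\O_B,X),\qquad X=\prod_{i=1}^n\O_{A_i}(x_i-x_n).
\end{equation}
The sum in \eqref{main} is then $\mathsf P_DX$.

Put $\tilde K=4L\,\e^{(w_0+3)/\theta}$ and define $s$ by $\e^{-t_0-s}=2r$. Then $\e^{-s}\le4Lr/\rho$, and $s\ge w_0/\theta$ when $r<\rho/\tilde K$. By remark~3 after lemma~\ref{lem:fields}, $X$ is a finite linear combination of products \eqref{Xs}, with $\hat x_i=x_i/2r$ and coefficients $O(r^{-\sum[A_i]-\epsilon})$. In particular $X\in\mathcal X$. Lemma~\ref{lem:PL} gives
\begin{equation}\label{distX}
\dist(X,E_D)\le C\,r^{-\sum[A_i]-\epsilon}\,\e^{-3D}\,(\tilde Kr/\rho)^{\theta D}.
\end{equation}
Moreover,
\[
\|X-\mathsf P_DX\|\le(1+C\e^{2D})\dist(X,E_D).
\]
Each $Y$ allowed in the theorem is a finite linear combination of elements of some $\Y_k$. This proves \eqref{main}. Using \eqref{asymdist} in place of \eqref{distX} gives the statement for fixed $D$.

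Finally, if $[B]=D>0$, then $\O_B$ is orthogonal to $E_{D-1/2}$, so $|\C^B|\le\dist(X,E_{D-1/2})$. By \eqref{equiv}, $\|\O_B\|\le C\e^{2D}$, and there are at most $C\e^D$ such $B$. With \eqref{distX} we obtain
\begin{equation}\label{abs}
\sum_B|\C^B_{A_1\dots A_n}|\,\|\O_B\|_{j_0}<\infty.
\end{equation}
This is the absolute convergence, and the proof is complete.\qed

\section{Proof of thm.~\ref{thm2}}\label{sec:pf2}

Let $j$ and $j'$ be the values of $j_0$ that belong to $\rho$ and $\rho'$. The norm $\|\cdot\|_j$ is centered at $x_m$, and $\|\cdot\|_{j'}$ at $x_n$. Since $\tilde K\ge4L$, all the points are within $\frac12L^{-j'}$ of $x_n$. So $2L^{-j}\le\rho<L^{-j'}$, and $j>j'$.

Write $X$ for the product of the first $m$ fields and $X'$ for the product of the others. The points of $X'$ are at distance at least $\rho$ from $x_m$. The points of any $Y\in\Y_k(j')$ are at distance at least $L^{-j'}$ from all $x_i$. Hence there is $k_0$, independent of $k$ and $Y$, such that $X'Y$ is a fixed finite linear combination of elements of $\Y_{k+k_0}(j)$.

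For large $k$ we have $(1+2^{-j})(k+k_0)\le(1+2^{-j'})k$. By \eqref{weights}, this gives $\mathsf w_j(k+k_0)\le C\,\mathsf w_{j'}(k)$ for all $k$. Therefore
\[
\|X''X'\|_{j'}\le C\|X''\|_j
\]
for every linear combination $X''$ of $X$ and local fields at $x_m$.

By section~\ref{sec:pf1}, the series $X=\sum_C\C^C_{A_1\dots A_m}\O_C(x_m)$ converges absolutely in $\|\cdot\|_j$. So
\[
XX'=\sum_C\C^C_{A_1\dots A_m}(x_1,\dots,x_m;\rho)\ \O_C(x_m)\,X'
\]
converges absolutely in $\|\cdot\|_{j'}$. Apply to both sides the bounded functional $(\O_B,\,\cdot\,)$ that defines the coefficients \eqref{coef} at the length $\rho'$. The result is \eqref{fact}.\qed

\section{Summary and outlook}

In the weakly coupled massive Gross--Neveu model, the local fields at a point are complete. Their OPE converges geometrically in a basis adapted to the factorization length, and its coefficients satisfy the factorization identities. Thus the two properties that \cite{HH} established at fixed loop order hold at finite coupling in an asymptotically free theory.

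Three questions remain open for this model. The first is whether a single basis, preferably an explicit one, works for all $\rho$. The second is whether $\tilde K$ can be lowered to $1$. The third is whether the results extend to strong coupling and to the massless model.

Fermi statistics entered through the convergence of each renormalization group step. The continuation in section~\ref{sec:complex} used, in addition, the fact that the running coupling decreases faster than the estimates on the spiral deteriorate. One may therefore hope to use the method for other asymptotically free theories, once their renormalization group is under control for complex metrics.

\appendix

\section{Proof of lemma~\ref{lem:int}}\label{app:A}

(a) We use the Brydges--Battle--Federbush formula for fermions; see \cite{Les,AR} and appendix~D of \cite{GMR}. It expresses the cumulant of $n$ monomials as a sum over sets of $n-1$ pairs of legs that connect the monomials into a tree. Each term is, up to sign, the product of the covariances of these pairs times a probability average of Pfaffians in the remaining legs. The entries of the Pfaffians are $s_{ii'}C(\xi,\xi')$, where $\xi$ and $\xi'$ belong to the monomials $i$ and $i'$, and $(s_{ii'})$ is positive semidefinite with unit diagonal. The square of such a Pfaffian is a Gram determinant. By Hadamard's inequality, the Pfaffian is at most $\prod w(\xi)$ in modulus.

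Take $n=m+k$ and root the tree at $F_1$. At a vertex with $l$ legs and degree $e$, there are at most $e!\,3^l$ ways to assign the legs to the tree lines, the Pfaffian and the external field. By Cayley's formula for trees with given degrees, $\sum_{\rm trees}\prod_ie_i!\le n!\,c^n$.

Let $R_i$ be the radius of vertex $i$ about its anchor, and let $\Delta$ be the total length of the tree lines. The radius of the result about $y_1$ is at most $2\sum R_i+\Delta$. So is $\max_id(y_i,y_1)$. For each non-root vertex, consider the distance from its anchor to the leg of its parent to which it is attached. These distances add up to at most $\sum R_i+\Delta$.

The norms and the covariances supply the factor $\exp(-5a\sum R_i-5a\Delta)$. This pays for the weight $\e^{aR}$ of the result and for the decay in \eqref{tree}. It also leaves a factor $\e^{-a\cdot\text{distance}}$ for each non-root vertex. Summing over the anchors of the copies of $V$, from the leaves to the root, gives a constant per vertex. This proves \eqref{tree}.

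If $m=1$ and the weight $\e^{aR}$ is omitted from the result, then $R_1$ is not used. For $\E_C$ there is no tree, and each leg is either external or in the Pfaffian. All terms are contractions with Gevrey kernels, so they do not depend on the measures chosen to represent the functionals.

(b) Let $\tilde w=\e^{|\alpha|^2/2}h\,\ell^{-1/2-|\alpha|}$. Let $\mathcal H$ be the Hilbert space of functions with
\[
\|\varphi\|^2=\sum_\alpha\int|\partial^\alpha\varphi|^2\,\tilde w^{-2}\,\ell^{-2}\,d^2x<\infty.
\]
By the Sobolev inequality on a ball of radius $1$ for $d$, evaluation at a leg $\xi$ is given by a vector $f_\xi\in\mathcal H$ of norm at most
\[
c^{1+|\alpha|}\,\e^{(|\alpha|+2)^2/2}\,h\,\ell^{-1/2-|\alpha|}\le c'\,w_{a_0}(\xi).
\]
The function $g_{\xi'}=C(\cdot,\xi')$ has norm at most $c'\|C\|\,w_{a_0}(\xi')$, and the rate $5a_0$ is enough for this. For small $\gamma$, rescaling the two families of vectors gives the Gram bound. The decay bound is immediate.\qed

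\section{Proof of lemma~\ref{lem:loc}}\label{app:B}

(a) Write $V-V\circ\Theta=\sum_{y'}F_{y'}$ over the net. Each term of $F_{y'}$ has a leg in the closure of $\{\Theta\ne1\}$. With a loss of margin,
\[
\|F_{y'}\|_{y'}\le c\,\varepsilon\,\e^{-2\dist(y',\{\Theta\ne1\})}.
\]
Take the derivative of $I_C$ in the direction $F_{y'}$, at any point of the segment from $V\circ\Theta$ to $V$. By lemma~\ref{lem:int}, it is anchored at $y'$ and obeys the same bound. Composing it with $\Theta'$ leaves only terms with a leg in $\supp\Theta'$, which gains $\e^{-2\dist(y',\supp\Theta')}$. The two distances add up to at least $r$. Hence
\[
\|(I_CV-I_C(V\circ\Theta))\circ\Theta'\|\le c\,\varepsilon\,\e^{-r},
\]
and the same holds for the primed pair in its own geometry.

The action $I_C(V\circ\Theta)$ is supported in $U$. It is unchanged if $C$ is multiplied, in both variables, by a cutoff function equal to $1$ on $U$ and supported in $2U$. So $I_C(V\circ\Theta)$ and $I_{C'}(V'\circ\Theta)$ can be estimated in one geometry. There $(V,C)\mapsto I_CV$ is holomorphic and $O(\|V\|)$, and Cauchy's estimate bounds their difference by $c\delta$.

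(b) First replace $F$ by $F'\circ\Theta$, which gives the first term of the bound. Next replace $V$ by $V\circ\Theta$. The second derivative of $I_C$ in the directions $F'\circ\Theta$ and $F_{y'}$ carries the extra factor $\e^{-2d(y,y')}$ from \eqref{tree}. Summing over $y'$ gives an error of at most $c\,\e^{-r}\|F'\|_y$.

Now compare with the primed data as in (a), and undo the replacements in the primed geometry. Composing a functional anchored at $y$ with $\Theta$ or $\Theta'$ changes only terms of radius at least $r$. So each such change costs a relative error $c\,\e^{-r}$.

(c) Write $W=\sum_yW(\vartheta_y\psi,\psi,\dots,\psi)$. The functional $W(\vartheta_y\psi,\Theta_y\psi,\dots,\Theta_y\psi)$ is obtained from $W\circ\Theta_y$ by localizing one leg near $y$. So its norm anchored at $y$ is at most $c\|W\circ\Theta_y\|_{ca}$. Its difference from $W(\vartheta_y\psi,\psi,\dots,\psi)$ has one leg within distance $2$ of $y$ and another at distance at least $r$. The norm of this difference is at most $c\,\e^{-r}\|W\|_{ca}$.\qed

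\begin{thebibliography}{99}

\bibitem{Wilson} K.~G.~Wilson, Non-Lagrangian models of current algebra, \emph{Phys. Rev.} \textbf{179} (1969) 1499.

\bibitem{Hollands} S.~Hollands, Quantum field theory in terms of consistency conditions I, \emph{SIGMA} \textbf{5} (2009) 090.

\bibitem{HW} S.~Hollands and R.~M.~Wald, Axiomatic quantum field theory in curved spacetime, \emph{Commun. Math. Phys.} \textbf{293} (2010) 85; The operator product expansion in quantum field theory, arXiv:2312.01096.

\bibitem{HK} S.~Hollands and C.~Kopper, The operator product expansion converges in perturbative field theory, \emph{Commun. Math. Phys.} \textbf{313} (2012) 257.

\bibitem{HH} J.~Holland and S.~Hollands, Operator product expansion algebra, \emph{J. Math. Phys.} \textbf{54} (2013) 072302, arXiv:1205.4904.

\bibitem{HHK} J.~Holland, S.~Hollands and C.~Kopper, The operator product expansion converges in massless $\varphi^4_4$-theory, \emph{Commun. Math. Phys.} \textbf{342} (2016) 385.

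\bibitem{HH2} J.~Holland and S.~Hollands, Associativity of the operator product expansion, \emph{J. Math. Phys.} \textbf{56} (2015) 122303, arXiv:1507.07730.

\bibitem{Mack} G.~Mack, Convergence of operator product expansions on the vacuum in conformal invariant quantum field theory, \emph{Commun. Math. Phys.} \textbf{53} (1977) 155.

\bibitem{PRER} D.~Pappadopulo, S.~Rychkov, J.~Espin and R.~Rattazzi, OPE convergence in conformal field theory, \emph{Phys. Rev. D} \textbf{86} (2012) 105043.

\bibitem{Bos} H.~Bostelmann, Operator product expansions as a consequence of phase space properties, \emph{J. Math. Phys.} \textbf{46} (2005) 082304.

\bibitem{IM} D.~Iagolnitzer and J.~Magnen, Large momentum properties and Wilson short distance expansion in non-perturbative field theory, \emph{Commun. Math. Phys.} \textbf{119} (1988) 609.

\bibitem{KVW} A.~Karrila, T.~Virtanen and C.~Webb, Operator product expansions of derivative fields in the sine-Gordon model, preprint (2025).

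\bibitem{GP} M.~Gubinelli and P.~Paulovics, Composite local observables of sine-Gordon via stochastic analysis, arXiv:2611.14296.

\bibitem{GMRS} A.~Giuliani, V.~Mastropietro, S.~Rychkov and G.~Scola, Non-trivial fixed point of a $\psi^4_d$ fermionic theory, II: Anomalous exponent and scaling operators, \emph{Commun. Math. Phys.} (2025).

\bibitem{GN} D.~J.~Gross and A.~Neveu, Dynamical symmetry breaking in asymptotically free field theories, \emph{Phys. Rev. D} \textbf{10} (1974) 3235; P.~K.~Mitter and P.~H.~Weisz, \emph{Phys. Rev. D} \textbf{8} (1973) 4410.

\bibitem{GK} K.~Gawedzki and A.~Kupiainen, Gross--Neveu model through convergent perturbation expansions, \emph{Commun. Math. Phys.} \textbf{102} (1985) 1.

\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau and R.~S\'en\'eor, A renormalizable field theory: the massive Gross--Neveu model in two dimensions, \emph{Commun. Math. Phys.} \textbf{103} (1986) 67.

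\bibitem{DR} M.~Disertori and V.~Rivasseau, Continuous constructive fermionic renormalization, \emph{Ann. Henri Poincar\'e} \textbf{1} (2000) 1.

\bibitem{Duch} P.~Duch, Construction of Gross--Neveu model using Polchinski flow equation, arXiv:2403.18562.

\bibitem{Les} A.~Lesniewski, Effective action for the Yukawa$_2$ quantum field theory, \emph{Commun. Math. Phys.} \textbf{108} (1987) 437.

\bibitem{GMR} A.~Giuliani, V.~Mastropietro and S.~Rychkov, Gentle introduction to rigorous renormalization group: a worked fermionic example, \emph{JHEP} \textbf{01} (2021) 026, arXiv:2008.04361.

\bibitem{Simon} B.~Simon, The definition of molecular resonance curves by the method of exterior complex scaling, \emph{Phys. Lett. A} \textbf{71} (1979) 211.

\bibitem{KS} M.~Kontsevich and G.~Segal, Wick rotation and the positivity of energy in quantum field theory, \emph{Q. J. Math.} \textbf{72} (2021) 673.

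\bibitem{Keldysh} M.~V.~Keldysh, On the completeness of the eigenfunctions of some classes of non-selfadjoint linear operators, \emph{Russian Math. Surveys} \textbf{26}, no.~4 (1971) 15.

\bibitem{AN} S.~Agmon and L.~Nirenberg, Properties of solutions of ordinary differential equations in Banach space, \emph{Comm. Pure Appl. Math.} \textbf{16} (1963) 121.

\bibitem{NSVZ} V.~A.~Novikov, M.~A.~Shifman, A.~I.~Vainshtein and V.~I.~Zakharov, Wilson's operator expansion: can it fail?, \emph{Nucl. Phys. B} \textbf{249} (1985) 445.

\bibitem{BP} E.~Berkson and H.~Porta, Semigroups of analytic functions and composition operators, \emph{Michigan Math. J.} \textbf{25} (1978) 101.

\bibitem{Coppel} W.~A.~Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Mathematics 629, Springer, 1978.

\bibitem{AR} A.~Abdesselam and V.~Rivasseau, Explicit fermionic tree expansions, \emph{Lett. Math. Phys.} \textbf{44} (1998) 77.

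\end{thebibliography}

\end{document}
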